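\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{mydef}{Definition}

\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\E}{\mathrm{E}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\J}{\mathrm{J}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\CM}{\mathrm{CM}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Val}{\mathrm{Val}}
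\newcommand{\ord}{\mathrm{ord}}
\newcommand{\eps}{\varepsilon}

\title{Optimal lower bounds for the CM degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the CM minimization inequality conjectured by Odaka: a polarized family over a curve whose special fibre is K-semistable has the least CM degree among all families that agree with it away from that fibre. The polarization is arbitrary, and the fibre may have semi-log canonical singularities. The minimizer is unique when the fibre is uniformly K-stable. When the fibre is unstable we find the optimal lower bound for the CM degree, and show that the best constant is the stability threshold of the fibre. As applications we obtain uniqueness of uniformly K-stable limits, and we show that for log canonical pairs K-semistability and uniform K-stability are equivalent to their analogues for arcs.
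\end{abstract}

\maketitle

\section{Introduction}

\noindent A basic problem in the moduli theory of polarized varieties is to single out a preferred limit of a one-parameter family. In geometric invariant theory, semistable limits minimize the degree of the polarization along the family, see \cite{WX}. For K-stability the relevant line bundle is the CM line bundle. It need not be ample on the Hilbert scheme \cite{FR}, so the classical argument with invariant sections is not available. Odaka conjectured that the conclusion holds nevertheless. This is a quantitative form of the expected separatedness of moduli spaces of K-stable varieties.

We work over $\mathbb{C}$. Let $(C,0)$ be a smooth projective pointed curve. A \emph{polarized family} $(\cX,\Delta,\cL)\to C$ consists of a normal projective variety $\cX$ mapping onto $C$ with connected fibres of dimension $n\geq 1$, an effective $\Q$-divisor $\Delta$ whose components dominate $C$, and a relatively ample $\Q$-line bundle $\cL$. Its \emph{CM degree} is
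$$
\CM(\cX):=\frac1V\Big((K_{\cX/C}+\Delta)\cdot\cL^n+\frac{\bar S}{n+1}\,\cL^{n+1}\Big),
$$
where $V=L_c^n$ and $\bar S=-nV^{-1}(K_{X_c}+\Delta_c)\cdot L_c^{n-1}$ are computed on a general fibre. A \emph{model} of $\cX$ is a polarized family $(\cX',\Delta',\cL')$ together with an isomorphism to $(\cX,\Delta,\cL)$ over $C\setminus\{0\}$. It is \emph{trivial} if this extends to an isomorphism $\cX'\simeq\cX$ under which $\cL'-\cL$ is a multiple of the special fibre $X_0$.

The family is \emph{locally stable} if, near $X_0$, the divisor $K_\cX+\Delta$ is $\Q$-Cartier and $(\cX,\Delta+X_0)$ is log canonical. The special fibre $(X_0,\Delta_0,L_0)$ is then a polarized semi-log canonical pair. A $\Q$-Gorenstein family whose special fibre is a K-semistable demi-normal pair is automatically locally stable, by \cite{Oda2,OS} and inversion of adjunction \cite[Chapter 2]{Kol}.

\begin{conj}[Odaka, see \cite{Hat}]\label{Conj}
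Let $\cX$ be a locally stable polarized family with K-semistable special fibre. Then $\CM(\cX')\geq\CM(\cX)$ for every model $\cX'$. If the special fibre is K-stable, equality holds only for trivial models.
\end{conj}

\noindent The first results concern polarizations tied to the canonical class: see Wang--Xu \cite{WX} for canonically polarized fibres, Odaka \cite{Oda3} for Calabi--Yau fibres, and \cite{BX,Xu} for Fano fibres. For general polarizations the strongest results known to us are due to Hattori \cite{Hat}. He treats smooth fibres that have a constant scalar curvature K\"ahler (cscK) metric and discrete automorphism group. He also treats fibres that are \emph{specially} K-(semi)stable, a sufficient condition for K-(semi)stability formulated through the $\delta$-invariant and J-stability. Our first main result establishes the conjectured inequality for all fibres.

\begin{thm}\label{Thm main}
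Let $(\cX,\Delta,\cL)\to C$ be a locally stable polarized family. If $(X_0,\Delta_0,L_0)$ is K-semistable, then every model $\cX'$ satisfies
$$
\CM(\cX')\geq\CM(\cX).
$$
If $(X_0,\Delta_0,L_0)$ is uniformly K-stable, then equality holds if and only if $\cX'$ is trivial.
\end{thm}

\noindent The fibre $X_0$ may be singular or reducible and may have automorphisms. Nothing beyond normality is assumed of the singularities of $\cX'$.

\begin{rem}
We prove the equality clause of Conjecture \ref{Conj} under uniform K-stability only, and we do not know whether it holds for fibres that are K-stable but not uniformly so. For manifolds with discrete automorphism group, it is the uniform notion that is equivalent to existence of a cscK metric, by Trusiani \cite{Tru}; see also \cite{BJ2,DZ}.
\end{rem}

\subsection{A formula for the optimal constant when the fibre is unstable}
In his study of Donaldson's J-functional, Sj\"ostr\"om Dyrefelt \cite{SD} determined the best coercivity constant in the range where it is negative. We ask the corresponding question for the CM degree: how far can it drop when $X_0$ is unstable? The size of a model is measured by
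$$
\|\cX'\|:=\frac1V\Big(\frac{\cL'^{\,n+1}-\cL^{n+1}}{n+1}-(\cL'-\cL)\cdot\cL'^{\,n}\Big)\geq0,
$$
computed on a common resolution. This is the analogue of the functional $\mathrm I-\J$. Set
$$
\Gamma(\cX):=\sup\{\delta\in\mathbb{R}\;:\;\CM(\cX')-\CM(\cX_{C'})\geq\delta\|\cX'\|\ \text{ for all }C',\cX'\}.
$$
Here $(C',0')\to(C,0)$ runs over finite pointed covers, $\cX_{C'}$ is the normalized base change, and $\cX'$ runs over its models. The fibre has its own stability threshold
$$
\Gamma(X_0):=\sup\{\delta\in\mathbb{R}\;:\;\M(\chi)\geq\delta\|\chi\|\ \text{ for all test configurations }\chi\},
$$
where $\M$ is the non-Archimedean Mabuchi functional and $\|\cdot\|$ is the minimum norm, see Section \ref{Section setup}. We allow the value $-\infty$. The fibre is K-semistable if $\Gamma(X_0)\geq0$, and uniformly K-stable if $\Gamma(X_0)>0$.

\begin{thm}\label{Thm threshold}
Let $\cX$ be a locally stable polarized family. If the special fibre is not uniformly K-stable, then
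$$
\Gamma(\cX)=\Gamma(X_0).
$$
If it is uniformly K-stable, then $0\leq\Gamma(\cX)\leq\Gamma(X_0)$, and $\Gamma(\cX)\geq n^{-2}\Gamma(X_0)$ when $X_0$ is irreducible. In particular, the special fibre is K-semistable if and only if $\cX$ minimizes the CM degree after every finite base change.
\end{thm}

\noindent In the unstable range the optimal constant therefore depends only on the fibre, and not on the family containing it.

\subsection{Uniqueness of limits and stability with respect to arcs}
The main application is the valuative criterion of separatedness. For Fano varieties it is due to Blum--Xu \cite{BX}.

\begin{cor}\label{Cor separated}
Let $\cX$ and $\cX'$ be locally stable polarized families that are isomorphic over $C\setminus\{0\}$. If the special fibre of $\cX$ is uniformly K-stable and that of $\cX'$ is K-semistable, then the isomorphism extends over $C$.
\end{cor}

\noindent Our results have content even for a product family. Its models are degenerations that need not carry a $\Gm$-action, that is, arcs in the sense of Donaldson \cite{Don}. We show that test configurations suffice to detect K-semistability and uniform K-stability with respect to arcs, see Corollary \ref{Cor arcs}.

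\subsection{The method and its sources}
A model $\cX'$ induces a filtration of the section ring of $X_0$, as in \cite{BX,Hat}. This filtration need not be finitely generated. Its finitely generated approximations recover the leading coefficient of its weight function, but the Donaldson--Futaki invariant is a subleading coefficient, over which they give no direct control.

We therefore express the Mabuchi functional, up to a small error, as a difference quotient of two \emph{leading} coefficients, one for $\cL$ and one for $\cL-\eps(K_{\cX/C}+\Delta)$. To pass between these polarizations we use the key observation of \cite{SD}: Donaldson's functional is linear in the twisting class, and twisting by the polarization itself gives the norm. The second leading coefficient is then controlled by the filtration. The first is the volume of an adjoint divisor, and we control it with a log canonical model over a two-dimensional base.

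Several other ideas are borrowed. Approximating the entropy by a difference quotient of energies, after adding a small multiple of the log discrepancy, is due to Darvas--Zhang \cite{DZ}. Moving the polarization in the canonical direction to decrease the CM degree goes back to Li--Xu \cite{LX}. Proposition \ref{Prop adjoint} is modelled on the use of minimal models to prove lower semicontinuity of plurigenera \cite{Nak}. The surface $xu=t$ is the one that defines S-completeness \cite{AHH}.

\subsection{Organization of the paper}
Section \ref{Section prelim} introduces the functionals and states two results that we quote. Section \ref{Section proof} compares models with test configurations in both directions, and deduces Theorems \ref{Thm main} and \ref{Thm threshold}. Limits of families are treated in Section \ref{Section limits}, and arcs and automorphisms in Section \ref{Section arcs}.

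\section{Preliminaries}\label{Section prelim}

\subsection{Variational setup}\label{Section setup}
We use the formalism of \cite{BHJ}, in a form that covers models and test configurations at once. Fix a locally stable polarized family. We write $L$ for $\cL$ and $K$ for $K_{\cX/C}+\Delta$, and we keep these letters for all pullbacks and restrictions. Degrees $k$ of sections are always sufficiently divisible.

The difference of two CM degrees is local at $0$, by \eqref{Eq CM} below. Our results therefore make sense over any smooth pointed curve, and we shrink $C$ around $0$ whenever convenient. Thus we assume that $C$ is affine, that $t:C\to\A^1$ is \'etale and vanishes only at $0$, that all fibres are reduced, and that $(\cX,\Delta+X_0)$ is log canonical. We fix an integer $b>0$ such that $bL\pm K$ are relatively ample.

Let $\cZ$ be either $\cX\to C$ or $X_0\times\A^1\to\A^1$. In this section $t$ denotes the parameter on either base. Let $\Val(\cZ)$ be the set of valuations $w=\ord_P/\ord_P(t)$, where $P$ is a prime divisor over an irreducible component of $\cZ$, with centre in the special fibre. Let $A(w)$ be the log discrepancy of $P$ divided by $\ord_P(t)$. It is taken with respect to $(\cX,\Delta+X_0)$ in the first case. In the second it is taken with respect to the normalization, conductor included, of $(X_0\times\A^1,\Delta_0\times\A^1+X_0\times0)$. Local stability gives $A\geq0$ in both cases.

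A nonzero rational relative $n$-form $\sigma$ on a component of $\cZ$ can be viewed as a rational section of the $\Q$-line bundle $K$. Writing $w(\sigma)$ for its order as such, the definition of log discrepancy reads
\begin{equation}\label{Eq A}
A(w)+w(\sigma)=\frac{1+\ord_P(\sigma\wedge dt/t)}{\ord_P(t)},
\end{equation}
where on the right we take the order of a top-degree form along $P$.

\begin{mydef}
A \emph{potential} for $L$ on $\cZ$ is a function on $\Val(\cZ)$ of the form
$$
\varphi(w)=-k^{-1}\min_j w(h_j),
$$
where $h_0,\dots,h_N\in H^0(\cZ,kL)[t^{-1}]$ have no common zero on $\{t\neq0\}$. A \emph{test configuration} is a potential on $X_0\times\A^1$ defined by sections $h_j=t^{-\lambda_j}s_j$, with $s_j\in H^0(X_0,kL)$ and $\lambda_j\in\mathbb{Z}$.
\end{mydef}

\noindent The same definitions apply to any relatively ample $\Q$-line bundle. If $\varphi$ is a potential for $L$ and $c\in\Q_{>0}$, then $c\varphi$ is a potential for $cL$. If $L'-L$ is ample, then $\varphi$ is also a potential for $L'$: multiply the $h_j$ by generating sections of $k(L'-L)$. Both operations preserve test configurations.

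The \emph{graph} of $\varphi$ is the closure in $\cZ\times\PP^N$ of the graph of $[h_0:\dots:h_N]$. On it we have
$$
L_\varphi:=k^{-1}\cO(1)=L+D_\varphi,
$$
where $D_\varphi$ is a $\Q$-Cartier divisor supported on the special fibre and $\varphi(w)=w(D_\varphi)$. Let $\sum b_iP_i$ be the special fibre of the normalized graph, and put $w_i=\ord_{P_i}/b_i$. The Monge--Amp\`ere measure of $\varphi$ is the probability measure
$$
\MA(\varphi):=V^{-1}\sum_i b_i\,(P_i\cdot L_\varphi^n)\,\delta_{w_i}.
$$
For a $\Q$-line bundle $\theta$ on $\cX$, put $\underline\theta:=nV^{-1}(\theta\cdot L^{n-1}\cdot X_0)$ and
$$
\E(\varphi):=\frac{1}{(n+1)V}\sum_{j=0}^nD_\varphi\cdot L_\varphi^j\cdot L^{n-j},\qquad
\R^\theta(\varphi):=\frac1V\sum_{j=0}^{n-1}D_\varphi\cdot\theta\cdot L_\varphi^j\cdot L^{n-1-j}.
$$
Donaldson's functional, the entropy and the Mabuchi functional are
$$
\E^\theta:=\R^\theta-\underline\theta\,\E,\qquad \Ent(\varphi):=\int A\;\MA(\varphi),\qquad \M:=\Ent+\E^K.
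$$
We also set
$$
\|\varphi\|:=\E(\varphi)-\int\varphi\,\MA(\varphi),\qquad \J(\varphi):=\int\varphi\,\MA(0)-\E(\varphi).
$$
These last five functionals are unchanged when a constant is added to $\varphi$. Since $\R^L(\varphi)=(n+1)\E(\varphi)-\int\varphi\,\MA(\varphi)$, we obtain the algebraic form of the identity on which \cite{SD} is based:
\begin{equation}\label{Eq shift}
\E^L(\varphi)=\|\varphi\|,\qquad \E^{\theta+aL}(\varphi)=\E^\theta(\varphi)+a\|\varphi\|.
\end{equation}

For test configurations, $\|\cdot\|$ is the minimum norm \cite{Der,BHJ}. Both $\M$ and $\|\cdot\|$ are multiplied by $q$ under the base change $t\mapsto t^q$. The functional $\M$ is at most the Donaldson--Futaki invariant, and the two agree after a suitable base change and partial normalization. Hence $\Gamma(X_0)\geq0$ and $\Gamma(X_0)>0$ are the usual notions of K-semistability and uniform K-stability. See \cite[Sections 3, 7 and 8]{BHJ}, and \cite{Oda1,OS} for the demi-normal case.

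A model $\cX'$ defines a potential $\varphi$ on $\cX$, through generating sections of a very ample multiple of $\cL'$. Every potential arises in this way, from the ample model of $L_\varphi$ on its normalized graph. We have $\|\cX'\|=\|\varphi\|$, and $\cX'$ is trivial precisely when $\varphi$ is constant. On the normalized graph $\cY$, with $\Delta_\cY$ the strict transform of $\Delta$,
$$
K_{\cY/C}+\Delta_\cY=K+\sum_i\big(b_iA(w_i)+b_i-1\big)P_i.
$$
Intersecting with $L_\varphi^n$ and using the projection formula gives
\begin{equation}\label{Eq CM}
\CM(\cX')-\CM(\cX)=\M(\varphi)+V^{-1}\sum_i(b_i-1)(P_i\cdot L_\varphi^n)\geq\M(\varphi).
\end{equation}

\subsection{Energy estimates}
The following estimates are standard. We prove them because our special fibre may be reducible.

\begin{lem}\label{Lemma basic}
Let $\chi$ and $\psi$ be potentials for $L$ on $\cZ$.
\begin{enumerate}
\item $\int(\psi-\chi)\MA(\psi)\leq\E(\psi)-\E(\chi)\leq\int(\psi-\chi)\MA(\chi)$.
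\item $0\leq n^{-1}\J(\psi)\leq\|\psi\|\leq n\J(\psi)$.
\item If $\chi\leq\psi$ on the support of $\MA(\psi)$, then $\chi\leq\psi$ everywhere.
\item If $\chi\leq\psi$ and $d:=\E(\psi)-\E(\chi)$, then for $\theta\in\{K,L\}$
$$
|\E^\theta(\psi)-\E^\theta(\chi)|\leq c(n,b)\big(d+(d\sup|\chi|)^{1/2}\big).
$$
\end{enumerate}
\end{lem}

\begin{proof}
Work on a normal modification dominating both graphs, and put $D=D_\psi-D_\chi$. Expanding the definitions, $\E(\psi)-\E(\chi)$ is the average of the numbers
$$
c_j=V^{-1}D\cdot L_\psi^j\cdot L_\chi^{n-j},\qquad 0\leq j\leq n.
$$
If $\Theta$ is a product of $n-1$ relatively nef classes, the form $(D_1,D_2)\mapsto D_1\cdot D_2\cdot\Theta$ on divisors supported on the special fibre is negative semidefinite, by Zariski's lemma (see \cite[Lemma 1]{LX}). Hence $c_0\geq\dots\geq c_n$. This gives (1), and taking $\chi=0$ gives (2).

For (3), consider the normal ample model of $L_\psi$ over a component of $\cZ$. The components of its special fibre define valuations in the support of $\MA(\psi)$. The sections defining $\chi$ are thus regular in codimension one as sections of $kL_\psi$ on this model. By normality they are regular, and so $\chi\leq\psi$.

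For (4), we have $\R^\theta(\psi)-\R^\theta(\chi)=V^{-1}\sum_jD\cdot\theta\cdot\Theta_j$, where $\Theta_j=L_\psi^j\cdot L_\chi^{n-1-j}$. As $D$ is effective, $|D\cdot K\cdot\Theta_j|\leq b\,D\cdot L\cdot\Theta_j$. It therefore suffices to bound
$$
D\cdot L\cdot\Theta_j=D\cdot L_\chi\cdot\Theta_j-D\cdot D_\chi\cdot\Theta_j.
$$
All the $c_j$ are non-negative, so the first term is at most $(n+1)Vd$. For the second, apply the Cauchy--Schwarz inequality together with
$$
-D^2\cdot\Theta_j=V(c_j-c_{j+1})\leq(n+1)Vd
$$
and $-D_\chi^2\cdot\Theta_j=D_\chi\cdot(L-L_\chi)\cdot\Theta_j\leq2V\sup|\chi|$.
\end{proof}

\subsection{Filtrations and log canonical models}
We shall use the following two results. The first is Fujita approximation for filtrations.

\begin{thm}[{\cite{BC}, \cite[Sections 3 and 5]{BJ1}}]\label{Thm filtration}
Let $(Y,L)$ be an irreducible polarized variety. Let $\cF$ be a decreasing multiplicative $\mathbb{Z}$-filtration of a Veronese subring of its section ring, whose jumping numbers in degree $k$ lie in $[-ck,0]$ for some constant $c$. Let $ke_k$ be the average of these jumping numbers. Let $\chi_k$ be the test configuration defined by the sections $t^{-\lambda}s$ with $s\in\cF^\lambda H^0(Y,kL)$. Then $e_k$ and $\E(\chi_k)$ converge to the same limit as $k=m!\to\infty$.
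\end{thm}

\begin{thm}[{Hacon--Xu \cite[Theorem 1.1]{HX}}]\label{Thm HX}
Let $W\to S$ be a projective morphism of normal quasi-projective varieties, let $(W,B)$ be a dlt pair with rational coefficients, and let $S^\circ\subset S$ be a non-empty open set. Suppose that $(W,B)$ has a good minimal model over $S^\circ$, and that every stratum of $\lfloor B\rfloor$ meets the preimage of $S^\circ$. Then $(W,B)$ has a good minimal model over $S$.
\end{thm}

\section{Specialization of potentials and proof of main results}\label{Section proof}

\subsection{Linearity in the twisting class and change of polarization}
For rational $0<\eps<1/(2b)$, let $L_\eps:=L-\eps K$, which is relatively ample. We write $\E_\eps$ and $\|\cdot\|_\eps$ for the functionals attached to $L_\eps$, normalized by the volume of $L_\eps$.

\begin{lem}\label{Lemma expansion}
Let $g$ be a potential for $L$ on $\cZ$ with $|g|\leq c$. Let $a=\pm b$, and suppose that $(1+a\eps)g$ is a potential for $L_\eps$. Then
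$$
\E_\eps\big((1+a\eps)g\big)=\E(g)-\eps\,\E^K(g)+a\eps\int g\,\MA(g)+O(\eps^2)
$$
and $\|(1+a\eps)g\|_\eps=\|g\|+O(\eps)$. The implied constants depend on $g$ only through $c$.
\end{lem}

\begin{proof}
The divisor $D_g$ lies between $-c$ and $c$ times the special fibre, and $K$ is a difference of relatively ample classes. So the numbers $D_g\cdot L_g^i\cdot L^j\cdot K^l$ with $i+j+l=n$ are bounded independently of $g$. This proves the second claim, and shows that the Taylor expansion below is uniform.

Write $L_\eps=(1+a\eps)(L-\eps'\theta)$, with $\theta=K+aL$ and $\eps'=\eps/(1+a\eps)$. By homogeneity,
$$
\E_\eps\big((1+a\eps)g\big)=(1+a\eps)\,\frac{(L_g-\eps'\theta)^{n+1}-(L-\eps'\theta)^{n+1}}{(n+1)\,(L-\eps'\theta)^n\cdot X_0},
$$
where the numerator is expanded as a multiple of $D_g$. The fraction equals $\E(g)-\eps'\E^\theta(g)+O(\eps^2)$. By \eqref{Eq shift}, the whole expression is
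$$
\E(g)-\eps\E^K(g)+a\eps\big(\E(g)-\|g\|\big)+O(\eps^2),
$$
which is the first claim.
\end{proof}

\subsection{Deformation to the normal cone}
Consider the smooth surface and the family
$$
S:=\{xu=t\}\subset C\times\A^2,\qquad \Pi:=\cX\times_CS.
$$
The map $(x,u):S\to\A^2$ is \'etale, and $\Gm$ acts with weight $1$ on $x$ and $-1$ on $u$. Each of the open sets $\{x\neq0\}$ and $\{u\neq0\}$ of $\Pi$ is isomorphic to $\cX\times\Gm$. Moreover
$$
\Pi\cap\{x=1\}=\cX\quad(\text{with }u=t),\qquad \Pi\cap\{x=0\}=X_0\times\A^1.
$$
From now on the coordinate on the last factor is called $u$. The Cartier divisor $\{x=0\}$ is reduced and has normal complement, so $\Pi$ is normal. Let $\Delta_\Pi$ be the pullback of $\Delta$. Then $K_{\Pi/S}+\Delta_\Pi=K$, since this holds outside the codimension two set $\{x=u=0\}$.

\begin{mydef}
Let $L'$ be a relatively ample $\Q$-line bundle on $\cX$. A \emph{weighted system} $\mathbf f$ for $L'$ is a finite collection of sections $s_j\in H^0(\cX,kL')$ without common zero, together with integers $\lambda_j$. Restricting the sections $u^{-\lambda_j}s_j$ to $x=1$ gives a potential $f^1$ on $\cX$. Restricting them to $x=0$ gives a test configuration $f^0$.
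\end{mydef}

\noindent The next two lemmas are stated for $L$, and apply equally to $L_\eps$.

\begin{lem}\label{Lemma semicontinuity}
Every weighted system $\mathbf f$ for $L$ satisfies $\E(f^0)\leq\E(f^1)$ and $\R^L(f^0)\leq\R^L(f^1)$.
\end{lem}

\begin{proof}
Let $\mathcal W\subset\Pi\times\PP^N$ be the closure of the graph of $[u^{-\lambda_j}s_j]$, and write $L_{\mathbf f}:=k^{-1}\cO(1)=L+D$. The divisor $D$ is supported on $\{u=0\}$, which is proper over the $x$-line. Hence, for any polynomial $Q$ of degree $n$ in $L$ and $L_{\mathbf f}$, the number $D\cdot Q\cdot\mathrm{div}(x-c)$ is independent of $c\in\mathbb{C}$.

The cycle $\mathrm{div}(x-1)$ is the graph of $f^1$. The cycle $\mathrm{div}(x)$ is the graph of $f^0$ plus an effective $(n+1)$-cycle $T$ lying over the point $x=u=0$ of $S$. On $T$ the class $L$ is pulled back from $X_0$, so $L^{n+1}\cdot T=0$. The sums defining $\E$ and $\R^L$ telescope on $T$, and we get
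$$
\E(f^1)-\E(f^0)=\frac{L_{\mathbf f}^{n+1}\cdot T}{(n+1)V},\qquad \R^L(f^1)-\R^L(f^0)=\frac{L\cdot L_{\mathbf f}^n\cdot T}{V}.
$$
Both numbers are non-negative, because $L$ and $L_{\mathbf f}$ are nef on $T$.
\end{proof}

\begin{lem}\label{Lemma saturation}
Let $f$ be a potential for $L$ on $\cX$ with $-c\leq f\leq0$, where $c$ is an integer, and let $\eta>0$. After shrinking $C$, there is a weighted system $\mathbf f$ with $-ck\leq\lambda_j\leq0$ such that
$$
f^1=f,\qquad -c\leq f^0\leq0,\qquad \E(f^0)\geq\E(f)-\eta.
$$
\end{lem}

\begin{proof}
Let $(\cX',\cL')$ be the model corresponding to $f$. Let $\Lambda_k$ and $\Lambda_k'$ be the localizations at $0$ of $H^0(\cX,kL)$ and $H^0(\cX',k\cL')$. They are free $\cO_{C,0}$-modules of the same rank $N_k$, and $t^{ck}\Lambda_k\subset\Lambda_k'\subset\Lambda_k$. Choose a basis $(s_j)$ of $\Lambda_k$ and integers $\lambda_j\in[-ck,0]$ such that $(t^{-\lambda_j}s_j)$ is a basis of $\Lambda_k'$. After shrinking $C$ this is a weighted system $\mathbf f_k$, with $f_k^1=f$ and $-c\leq f_k^0\leq0$. The colength of $\Lambda'_k$ in $\Lambda_k$ is $-\sum\lambda_j$, so asymptotic Riemann--Roch on the two models gives
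\begin{equation}\label{Eq RR}
\lim_k\frac{1}{kN_k}\sum_j\lambda_j=\E(f).
\end{equation}

Let $\cF^\lambda_k\subset H^0(X_0,kL)$ be the image of $\Lambda_k\cap t^\lambda\Lambda_k'$. This is a multiplicative filtration, and $\cF^\lambda_k$ is spanned by the $s_j|_{X_0}$ with $\lambda_j\geq\lambda$. For each irreducible component $Y$ of $X_0$ the restriction map to $H^0(Y,kL)$ is surjective. It induces a filtration $\cF_{Y,k}$, whose associated test configuration in degree $k$ is $f_k^0|_Y$. We have
$$
\dim\cF_k^\lambda\leq\sum_Y\dim\cF_{Y,k}^\lambda,\qquad N_k=\sum_Yh^0(Y,kL)+O(k^{n-1}).
$$
Now $\sum_j\lambda_j=-ckN_k+\sum_{-ck<\lambda\leq0}\dim\cF_k^\lambda$, and the same formula holds on each $Y$. So $\sum_j\lambda_j$ is at most the sum of all jumping numbers of all the $\cF_{Y,k}$, plus $O(k^n)$. Put $V_Y=L^n\cdot Y$. By \eqref{Eq RR} and Theorem \ref{Thm filtration},
$$
\E(f)\leq\lim_k\sum_Y\frac{V_Y}{V}\,\E(f_k^0|_Y)=\lim_k\E(f_k^0).
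$$
It remains to take $k$ large and divisible.
\end{proof}

\subsection{Adding the log discrepancy}
The following is the main geometric step. Its two inequalities point in opposite directions, which will allow us to bound the entropy on $X_0\times\A^1$ in terms of the entropy on $\cX$.

\begin{prop}\label{Prop adjoint}
Let $\mathbf f$ be a weighted system for $L_\eps$. There is a weighted system $\boldsymbol\psi$ for $L$ such that
\begin{enumerate}
\item $\psi^1\leq f^1+\eps A$ on $\Val(\cX)$;
\item $\psi^0\geq f^0+\eps A$ on the support of $\MA(\psi^0)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Construction.} Let $\rho:W\to\Pi$ be a projective $\Gm$-equivariant log resolution of $(\Pi,\Delta_\Pi+\{u=0\})$ and of the fractional ideal generated by the sections $u^{-\lambda_j}s_j$ of $\mathbf f$. These sections generate a multiple of $L_\eps+F$, where $F$ is a $\Q$-divisor supported on $\{u=0\}$. Let $(P_i)$ be the prime divisors of $W$ that are $\rho$-exceptional or contained in $\{u=0\}$, and put $B=\rho^{-1}_*\Delta_\Pi+\sum P_i$. Write
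$$
K_W+B=\rho^*(K_\Pi+\Delta_\Pi+\{u=0\})+\sum a_iP_i.
$$
Since $(\cX,\Delta)$ is log canonical, $a_i\geq0$ whenever $P_i\not\subset\{u=0\}$. Set
$$
G:=L+F+\eps\sum a_iP_i.
$$
Choose a general effective $\Q$-divisor $H\sim_\Q\eps^{-1}(L_\eps+F)$ with small coefficients. For a small rational $\eta>0$, put $B'=B-\eta\,\mathrm{div}(u)+H$. Then $(W,B')$ is log smooth and dlt, and
$$
K_W+B'\sim_{\Q,S}\eps^{-1}G.
$$

We check the hypotheses of Theorem \ref{Thm HX} for $S^\circ=\{u\neq0\}$. No component of $\lfloor B'\rfloor$ lies in $\{u=0\}$. As $B$ has simple normal crossing support containing $\{u=0\}$, no stratum of $\lfloor B'\rfloor$ lies there either. Over $S^\circ$, the divisor $G$ is the pullback of the relatively ample class $L$ plus an effective $\rho$-exceptional divisor. A minimal model program over $\Pi\cap\{u\neq0\}$ contracts this divisor and terminates \cite[Theorem 3.4]{Bir}. Its outcome is a good minimal model over $S^\circ$.

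Hence $(W,B')$ has a good minimal model over $S$. Since $G$ is big over $S$, it has a log canonical model $W^c$. Thus $W^c$ is normal and projective over $S$, and $W\dashrightarrow W^c$ is a birational contraction. The pushforward $G^c$ of $G$ is ample over $S$, and $H^0(W^c,kG^c)=H^0(W,kG)$. Over $S^\circ$ we have $(W^c,G^c)=(\Pi,L)$.

The space $H^0(W,kG)$ is a $\Gm$-invariant subspace of $H^0(\cX,kL)[u,u^{-1}]$. As $S$ is affine, $kG^c$ is therefore generated by finitely many homogeneous sections $h_j=u^{-\mu_j}s_j'$, with $s_j'\in H^0(\cX,kL)$. They generate $kL$ on $\Pi\cap\{u\neq0\}=\cX\times\Gm$, so the $s_j'$ have no common zero. Let $\boldsymbol\psi=(s_j',\mu_j)$. Replacing the sections of $\mathbf f$ by powers, we may assume that both systems have degree $k$. We may also assume that $k\eps$ is an integer and that $k\eps K$ is Cartier.

\smallskip
\emph{Proof of (1).} By equivariance $W\cap\{x\neq0\}\simeq W_1\times\Gm$, where $W_1=W\cap\{x=1\}$ is a log resolution of $\cX$. Restrict all divisors to $W_1$. The pair $(W_1,B)$ is log canonical, so $A(w)\geq\sum a_iw(P_i)$ for $w\in\Val(\cX)$. Since $h_j$ is a section of $kG$,
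$$
-k^{-1}w(h_j)\leq w(F)+\eps\sum a_iw(P_i)\leq f^1(w)+\eps A(w).
$$

\smallskip
\emph{Proof of (2).} Let $w$ be in the support of $\MA(\psi^0)$. It is given by a prime divisor $P$ on the normalized graph $\cY$ of $\psi^0$, lying over $Y\times\A^1$ for some component $Y$ of $X_0$, with $P\cdot L_{\psi^0}^n>0$. By properness of $W^c\to S$, the inclusion $Y\times\Gm\subset W^c$ induces a morphism
$$
\iota:\operatorname{Spec}\cO_{\cY,P}\to W^c.
$$
Let $p$ be the image of the closed point, and say that $h_0$ generates $kG^c$ at $p$. The functions $y_j=h_j/h_0$ are regular at $p$, so $k\psi^0(w)=-w(h_0)$. Because $P\cdot L_{\psi^0}^n>0$, we may number them so that $y_1,\dots,y_n$ restrict to algebraically independent functions on $P$.

Let $\sigma=dy_1\wedge\dots\wedge dy_n$, a rational relative $n$-form on $\Pi/S$. Choose a section $g=u^{-\lambda_j}s_j$ of $\mathbf f$ whose restriction to $Y\times\A^1$ satisfies $-w(g)=kf^0(w)$. Then
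$$
h:=g\,\sigma^{k\eps}
$$
is a rational section of $kL_\eps+k\eps K=kL$. We claim that it is a regular section of $kG^c$ at $p$. By normality, it is enough to check this along each prime divisor of $W^c$ through $p$. There are two cases.

Suppose that the divisor is not contained in $\{u=0\}$. At its generic point $W^c=\Pi$ is smooth over $S$, and both $g$ and the form $\sigma$ are regular. Since $\Delta_\Pi\geq0$, the section $h$ is regular there.

Otherwise the divisor is one of the $P_i$, because $W\dashrightarrow W^c$ is a contraction. The top-degree form $\sigma\wedge dx\wedge du/u$ has at most a simple pole along it. By the definition of $a_i$, this says that $\sigma$ has order at least $-a_i$ as a section of $K$. Also $\ord_{P_i}(g)\geq-k\,\ord_{P_i}(F)$. Hence $\ord_{P_i}(h)\geq-k(\ord_{P_i}(F)+\eps a_i)$, which proves the claim.

So $h/h_0$ is regular at $p$. Pulling it back by $\iota$, we find $w(h)\geq w(h_0)$ for the restrictions to $Y\times\A^1$. At the generic point of $Y\times\A^1$ the map $\Pi\to S$ is smooth, and this point is not in the support of $\Delta_\Pi$. The restriction of $\sigma$ is therefore the relative form $dy_1\wedge\dots\wedge dy_n$ on $Y\times\A^1$. Its product with $du/u$ has exactly a simple pole along $P$, since the residue is a nonzero multiple of $dy_1\wedge\dots\wedge dy_n|_P\neq0$. By \eqref{Eq A} we get $w(\sigma)=-A(w)$, and so
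$$
k\psi^0(w)=-w(h_0)\geq-w(h)=kf^0(w)+k\eps A(w).\qedhere
$$
\end{proof}

\subsection{From models to test configurations}

\begin{thm}\label{Thm specialization}
Let $\varphi$ be a potential for $L$ on $\cX$. There are test configurations $\psi_\eps$ for $(X_0,L_0)$ such that, as $\eps\to0$,
\begin{enumerate}
\item $\limsup\M(\psi_\eps)\leq\M(\varphi)$;
\item $\limsup\|\psi_\eps\|\leq\|\varphi\|$;
\item $\liminf\|\psi_\eps\|>0$ unless $\varphi$ is constant;
\item $\liminf\|\psi_\eps\|\geq n^{-2}\|\varphi\|$ if $X_0$ is irreducible.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{Lemma basic}(3), the supremum of $\varphi$ is attained at $\ord_Y$ for some component $Y$ of $X_0$. Normalize $\sup\varphi=0$, and choose an integer $c$ with $\varphi\geq-c$. The implied constants below depend on $\varphi$ but not on $\eps$.

The classes
$$
L_\eps-(1-b\eps)L=\eps(bL-K),\qquad (1+b\eps)L-L_\eps=\eps(bL+K)
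$$
are ample. Ampleness of the first shows that $f:=(1-b\eps)\varphi$ is a potential for $L_\eps$. Lemmas \ref{Lemma saturation} and \ref{Lemma semicontinuity} give a weighted system $\mathbf f=(s_j,\lambda_j)$ for $L_\eps$ with $\lambda_j\leq0$, $f^1=f$, $-c\leq f^0\leq0$ and
\begin{equation}\label{Eq same energy}
\E_\eps(f)-\eps^2\leq\E_\eps(f^0)\leq\E_\eps(f).
\end{equation}
Ampleness of the second shows that $\chi:=f^0/(1+b\eps)$ is a test configuration for $L$. It depends on $\eps$, but $-c\leq\chi\leq0$. Lemma \ref{Lemma expansion} thus gives
\begin{align}
\E_\eps(f)&=\E(\varphi)-\eps\E^K(\varphi)-b\eps\int\varphi\,\MA(\varphi)+O(\eps^2),\label{Eq exp 1}\\
\E_\eps(f^0)&=\E(\chi)-\eps\E^K(\chi)+b\eps\int\chi\,\MA(\chi)+O(\eps^2).\label{Eq exp 0}
\end{align}
Let $\boldsymbol\psi$ be the weighted system given by Proposition \ref{Prop adjoint}, and put $\psi_\eps:=\psi^0$.

\smallskip
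\emph{Step 1: an upper bound for $\E(\psi^0)$.} By Lemma \ref{Lemma semicontinuity}, Lemma \ref{Lemma basic}(1) and Proposition \ref{Prop adjoint}(1),
\begin{align*}
\E(\psi^0)\leq\E(\psi^1)&\leq\E(\varphi)+\int(\psi^1-\varphi)\MA(\varphi)\\
&\leq\E(\varphi)-b\eps\int\varphi\,\MA(\varphi)+\eps\Ent(\varphi).
\end{align*}
Using \eqref{Eq exp 1} and \eqref{Eq same energy}, this becomes
\begin{equation}\label{Eq upper}
\E(\psi^0)\leq\E_\eps(f^0)+\eps\M(\varphi)+O(\eps^2).
\end{equation}

\smallskip
\emph{Step 2: $\psi^0$ is close to $\chi$.} Put $\chi'=\chi-bc\eps$, so that $\chi'\leq f^0$. Since $A\geq0$, Proposition \ref{Prop adjoint}(2) and Lemma \ref{Lemma basic}(3) show that $\chi'\leq\psi^0$. The coefficients in \eqref{Eq exp 0} are bounded, so \eqref{Eq upper} yields
$$
0\leq\int(\psi^0-\chi')\MA(\psi^0)\leq\E(\psi^0)-\E(\chi')=O(\eps).
$$
Lemma \ref{Lemma basic}(4) now gives
\begin{equation}\label{Eq close}
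\E^K(\psi^0)=\E^K(\chi)+O(\eps^{1/2}),\qquad\|\psi^0\|=\|\chi\|+O(\eps^{1/2}).
\end{equation}
It follows that
\begin{equation}\label{Eq integrals}
\int\chi\,\MA(\psi^0)=\E(\psi^0)-\|\psi^0\|+O(\eps)=\int\chi\,\MA(\chi)+O(\eps^{1/2}).
\end{equation}

\smallskip
\emph{Step 3: proof of (1).} By Lemma \ref{Lemma basic}(1) and Proposition \ref{Prop adjoint}(2),
$$
\E(\psi^0)\geq\E(\chi)+\int(\psi^0-\chi)\MA(\psi^0)\geq\E(\chi)+b\eps\int\chi\,\MA(\psi^0)+\eps\Ent(\psi^0).
$$
Inserting \eqref{Eq integrals}, \eqref{Eq exp 0} and \eqref{Eq close}, we obtain
$$
\E(\psi^0)\geq\E_\eps(f^0)+\eps\M(\psi^0)-O(\eps^{3/2}).
$$
Comparison with \eqref{Eq upper} gives $\M(\psi^0)\leq\M(\varphi)+O(\eps^{1/2})$.

\smallskip
\emph{Step 4: proof of (2).} Recall that $\|\cdot\|=\R^L-n\E$. Lemma \ref{Lemma semicontinuity} for $L_\eps$ and \eqref{Eq same energy} give $\|f^0\|_\eps\leq\|f\|_\eps+n\eps^2$. By Lemma \ref{Lemma expansion} we get $\|\chi\|\leq\|\varphi\|+O(\eps)$, and we conclude by \eqref{Eq close}.

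\smallskip
\emph{Step 5: proof of (3) and (4).} By \eqref{Eq close} it suffices to bound $\|\chi\|$ from below. Let $Y$ be any component of $X_0$ with $\varphi(\ord_Y)=0$. As $f^1(\ord_Y)=0$ and all $\lambda_j\leq0$, there is an index $j$ with $\lambda_j=0$ and $s_j|_Y\neq0$. So $\chi(\ord_{Y\times0})=0$, which means that $\J(\chi|_Y)=-\E(\chi|_Y)$. The norm of $\chi$ is the average of the norms of its restrictions to the components, weighted by volume. Lemma \ref{Lemma basic}(2), applied on each component, gives
\begin{equation}\label{Eq norm lower}
\|\chi\|\geq-\frac{V_Y}{nV}\,\E(\chi|_Y).
\end{equation}
By \eqref{Eq same energy}--\eqref{Eq exp 0} we have $\E(\chi)\to\E(\varphi)$. If $X_0=Y$, then $-\E(\varphi)=\J(\varphi)\geq\|\varphi\|/n$, which proves (4).

For (3), suppose that $\varphi$ is not constant. Since $\varphi\leq0$, the sections defining $\varphi$ are regular on $\cX$. Their common zero set $\Sigma\subset X_0$ is non-empty, and $\Sigma\neq X_0$ because $\sup\varphi=0$. As $X_0$ is connected, some component $Y$ meets $\Sigma$ without being contained in it. Then $\varphi(\ord_Y)=0$, so \eqref{Eq norm lower} applies. Let $\mathfrak m\subset\cO_\cX$ be the ideal of a point $y\in Y\cap\Sigma$. There is a rational $\gamma>0$, independent of $\eps$, such that $f(w)\leq-2\gamma\,w(\mathfrak m)$ for all $w$. Consequently
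$$
w(s_j)\geq\lambda_j+2k\gamma\,w(\mathfrak m)\qquad\text{for all }w\in\Val(\cX).
$$
Let $m_0\in(0,1]$ be the minimum of $w(\mathfrak m)$ over the finitely many Rees valuations $w\in\Val(\cX)$ of $\mathfrak m$. If $\lambda_j\geq-k\gamma m_0$, then $w(s_j)\geq k\gamma\,w(\mathfrak m)$ for each of them. In that case $s_j$ is integral over $\mathfrak m^{k\gamma}$, and this persists after restriction to $Y$. Treating the indices with $\lambda_j<-k\gamma m_0$ separately, we find
$$
f^0(w)\leq-\gamma\min\{m_0,w(\mathfrak m\cO_Y)\}\leq-\gamma m_0\,w(\mathfrak n)\qquad\text{for }w\in\Val(Y\times\A^1),
$$
where $\mathfrak n$ is the ideal of $(y,0)\in Y\times\A^1$. Fix a rational $0<\eta\leq\gamma m_0/2$ so small that $w\mapsto-\eta\,w(\mathfrak n)$ is a potential for $L$ on $Y\times\A^1$. This potential lies above $\chi|_Y$. Since $\E$ is monotone,
$$
\E(\chi|_Y)\leq-\frac{\eta^{n+1}\,\mathrm{mult}_y(Y)}{(n+1)V_Y}.
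$$
The right-hand side is negative and independent of $\eps$, so (3) follows from \eqref{Eq norm lower}.
\end{proof}

\subsection{From test configurations to models}
In the other direction we argue as in semistable reduction in geometric invariant theory. After a highly ramified base change the family agrees with a product to high order, so that a test configuration can be transplanted into it.

\begin{prop}\label{Prop lifting}
Let $\chi$ be a test configuration with $\M(\chi)<\delta\|\chi\|$, where $\delta\in\mathbb{R}$. Then there are a finite pointed cover $C'\to C$ and a model $\cX'$ of $\cX_{C'}$ such that
$$
\CM(\cX')-\CM(\cX_{C'})<\delta\|\cX'\|.
$$
\end{prop}

\begin{proof}
We first improve the graph of $\chi$. After a base change $u\mapsto u^q$, its normalization has reduced special fibre. Let $\cY$ be the normalization of the graph in its open subset $X_0\times\Gm$. It agrees with the full normalization at the generic points of the special fibre, so it is smooth over $\A^1$ at those points. Replace $\chi$ by $(1-\eta)\chi$ for a small rational $\eta>0$. The strict inequality persists, and $L_\chi$ becomes relatively ample on $\cY$. Choose homogeneous generators $\bar h_j=u^{-\lambda_j}\bar s_j$ of $H^0(\cY,kL_\chi)$, with $k$ large. The graph defined by these sections is $\cY$ itself. Adding a constant to $\chi$, we may assume that $\lambda_j\leq0$.

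Lift the $\bar s_j$ to sections $s_j\in H^0(\cX,kL)$, which have no common zero after shrinking $C$. Let $C'=\{u^d=t\}\subset C\times\A^1$. The sections $h_j=u^{-\lambda_j}s_j$ define a potential $\varphi$ on $\cX_{C'}$, with graph $\cY'$. Modulo $u^d$ the schemes $\cX_{C'}$ and $X_0\times\A^1$ are canonically identified, and $h_j$ is identified with $\bar h_j$.

We claim that for every $m$, the graphs $\cY'$ and $\cY$ coincide modulo $u^m$ once $d$ is large. Cover $\cX$ by finitely many affine open sets on which $kL$ is trivial, and let $z_j$ be the coordinates of $\PP^N$. Over each of these sets, $\cY$ is defined by the $u$-saturation of the ideal generated by the $\bar h_iz_j-\bar h_jz_i$. The graph $\cY'$ is described in the same way. Choose finitely many homogeneous generators $Q$ of the saturation for $\cY$, and an integer $e$ such that each of them satisfies a relation
$$
u^eQ=\sum c_{ij}(\bar h_iz_j-\bar h_jz_i).
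$$
Lift the $c_{ij}$ modulo $u^d$ to $\cX_{C'}$, replace $\bar h$ by $h$, and divide by $u^e$. The result is an equation of $\cY'$ that is congruent to $Q$ modulo $u^{d-e}$. For $d\geq m+e$ we deduce that $\cY'$ is a closed subscheme of $\cY$ modulo $u^m$. Both are flat over $\mathbb{C}[u]/(u^m)$. Their fibres have the same Hilbert polynomial with respect to $kL+\cO(1)$, namely that of $(X_0,2kL)$. This proves the claim.

In particular, the special fibres of $\cY$ and $\cY'$ have the same components $P_i$. They have multiplicity one, and the same intersection numbers with $L$, $K$ and $\cO(1)$. Both graphs are smooth over the base at the generic point of each $P_i$. It remains to compare the values of the potentials and of $A$ at $\ord_{P_i}$.

The value of the potential is $-k^{-1}\min_j\ord_{P_i}(h_j)$. To compute $A$, work near the image in $\cX$ of the generic point of $P_i$, and choose there a generator $\omega$ of a Cartier multiple $rK$. Choose also regular functions $y_1,\dots,y_n$ that are algebraically independent on the component of $X_0$ over which $P_i$ lies. Put $\sigma=dy_1\wedge\dots\wedge dy_n$. Then $\sigma^r=g\,\omega$, where $g$ is regular because $\cX$ is normal and $\Delta\geq0$, and $g$ does not vanish on that component. By \eqref{Eq A}, on either graph $A(\ord_{P_i})$ is the order of $\sigma$ as a relative differential form, minus $r^{-1}\ord_{P_i}(g)$.

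All these orders can be read off modulo $u^m$, as soon as $m$ exceeds their values on $\cY$. For large $d$ we thus have $\M(\varphi)=\M(\chi)$ and $\|\varphi\|=\|\chi\|$. Let $\cX'$ be the model corresponding to $\varphi$. All multiplicities $b_i$ equal one, so equality holds in \eqref{Eq CM}, and the result follows.
\end{proof}

\subsection{Proof of main results}

\begin{proof}[Proof of Theorem \ref{Thm main}]
Let $\varphi$ be the potential of $\cX'$, and let $\psi_\eps$ be given by Theorem \ref{Thm specialization}. By \eqref{Eq CM},
\begin{equation}\label{Eq final}
\CM(\cX')-\CM(\cX)\geq\M(\varphi)\geq\limsup_{\eps\to0}\M(\psi_\eps).
\end{equation}
If the special fibre is K-semistable, the right-hand side is non-negative. If it is uniformly K-stable and $\cX'$ is not trivial, the right-hand side is at least $\Gamma(X_0)\liminf\|\psi_\eps\|$, which is positive by Theorem \ref{Thm specialization}(3). Trivial models give equality by \eqref{Eq CM}.
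\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm threshold}]
Proposition \ref{Prop lifting} gives $\Gamma(\cX)\leq\Gamma(X_0)$. A finite base change of $\cX$ is again locally stable, with the same special fibre \cite[Chapter 2]{Kol}, so \eqref{Eq final} applies to it. If $-\infty<\Gamma(X_0)\leq0$, Theorem \ref{Thm specialization}(2) gives
$$
\limsup\M(\psi_\eps)\geq\Gamma(X_0)\limsup\|\psi_\eps\|\geq\Gamma(X_0)\|\cX'\|,
$$
and therefore $\Gamma(\cX)\geq\Gamma(X_0)$. If $\Gamma(X_0)>0$, the two lower bounds follow from Theorem \ref{Thm main} and Theorem \ref{Thm specialization}(4).
\end{proof}

\begin{rem}
Suppose that $K|_{X_0}\equiv aL_0$ with $a\geq0$. By \eqref{Eq shift} we have $\M=\Ent+a\|\cdot\|$ on test configurations, so $\Gamma(X_0)\geq a$. Theorem \ref{Thm main} thus contains the minimization theorems for canonically polarized and Calabi--Yau fibres in \cite{WX,Oda3}.
\end{rem}

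\section{Applications part I: K-semistable limits of families}\label{Section limits}

\noindent Once a family has one K-semistable limit, the CM degree identifies all the others.

\begin{thm}\label{Thm limits}
Let $\cX$ be a locally stable polarized family with K-semistable special fibre, and let $\cX'$ be a locally stable model. The special fibre of $\cX'$ is K-semistable if and only if $\CM(\cX')=\CM(\cX)$.
\end{thm}

\begin{proof}
If both fibres are K-semistable, apply Theorem \ref{Thm main} in both directions. Conversely, suppose that the degrees agree. Under a finite base change both families remain normal near the special fibre, and their relative log canonical classes pull back. The difference of their CM degrees is thus multiplied by the ramification index, and remains zero. By Theorem \ref{Thm main}, the family $\cX'$ minimizes the CM degree after every finite base change. Its special fibre is then K-semistable by Theorem \ref{Thm threshold}.
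\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor separated}]
The two CM degrees agree by Theorem \ref{Thm limits}. The equality case of Theorem \ref{Thm main} shows that $\cX'$ is a trivial model.
\end{proof}

\noindent A compactified normal ample test configuration is a model of a product family over $\PP^1$, and its CM degree is its Donaldson--Futaki invariant. Theorem \ref{Thm limits} therefore has the following special case, proved for Fano varieties by Li--Wang--Xu \cite{LWX}.

\begin{cor}
Let $(X,\Delta,L)$ be a K-semistable polarized log canonical pair. If a locally stable ample test configuration has vanishing Donaldson--Futaki invariant, then its central fibre is K-semistable.
\end{cor}

\section{Applications part II: Arcs and automorphisms}\label{Section arcs}

\noindent Let $(X,\Delta,L)$ be a polarized log canonical pair. By an \emph{arc} we mean a model of $(X,\Delta,L)\times C$, for some pointed curve $(C,0)$. Stability with respect to such degenerations was introduced in \cite{Don} and developed by Dervan--Reboulet \cite{DR}. It is a priori stronger than stability with respect to test configurations.

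\begin{cor}\label{Cor arcs}
The pair $(X,\Delta,L)$ is K-semistable if and only if $\CM(\cX')\geq0$ for every arc $\cX'$. It is uniformly K-stable if and only if there is $\delta>0$ such that $\CM(\cX')\geq\delta\|\cX'\|$ for every arc.
\end{cor}

\begin{proof}
The product family over $\PP^1$ is locally stable, with irreducible special fibre. Its base changes are products, which have CM degree zero, and every pointed curve covers $(\PP^1,0)$. Both statements now follow from Theorem \ref{Thm threshold}.
\end{proof}

\noindent For smooth $X$ with discrete automorphism group and $\Delta=0$, the uniform statement was known by way of cscK metrics \cite{DR,Tru}. Uniform stability with respect to arcs forces the automorphism group to be finite \cite{DR}. In our setting this can be seen directly from separatedness. Fix a very ample multiple $rL$, and let $\mathrm{Aut}(X,\Delta,L)$ be the group of automorphisms of $(X,\Delta)$ that preserve its isomorphism class.

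\begin{cor}
If $(X,\Delta,L)$ is uniformly K-stable, then $\mathrm{Aut}(X,\Delta,L)$ is finite.
\end{cor}

\begin{proof}
The group is closed in $\mathrm{PGL}(H^0(X,rL))$, and hence affine. If it were infinite, there would be a smooth pointed curve $(C,0)$ and a morphism $C\setminus\{0\}\to\mathrm{Aut}(X,\Delta,L)$ that does not extend over $0$. After shrinking $C$, this is an automorphism of the polarized product family over $C\setminus\{0\}$. It extends over $C$ by Corollary \ref{Cor separated}, which is local at $0$. This is a contradiction.
\end{proof}

\begin{thebibliography}{Oda3}

\bibitem[AHH]{AHH} J. Alper, D. Halpern-Leistner and J. Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).

\bibitem[Bir]{Bir} C. Birkar, \emph{Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES 115 (2012).

\bibitem[BX]{BX} H. Blum and C. Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. 190 (2019).

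\bibitem[BC]{BC} S. Boucksom and H. Chen, \emph{Okounkov bodies of filtered linear series}, Compos. Math. 147 (2011).

\bibitem[BHJ]{BHJ} S. Boucksom, T. Hisamoto and M. Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier 67 (2017).

\bibitem[BJ1]{BJ1} S. Boucksom and M. Jonsson, \emph{A non-Archimedean approach to K-stability, I: Metric geometry of spaces of test configurations and valuations}, arXiv:2107.11221.

\bibitem[BJ2]{BJ2} S. Boucksom and M. Jonsson, \emph{On the Yau--Tian--Donaldson conjecture for weighted cscK metrics}, arXiv:2509.15016.

\bibitem[DZ]{DZ} T. Darvas and K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, arXiv:2509.15173.

\bibitem[Der]{Der} R. Dervan, \emph{Uniform stability of twisted constant scalar curvature K\"ahler metrics}, Int. Math. Res. Not. (2016).

\bibitem[DR]{DR} R. Dervan and R. Reboulet, \emph{Arcs, stability of pairs and the Mabuchi functional}, preprint (2024).

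\bibitem[Don]{Don} S. K. Donaldson, \emph{Stability, birational transformations and the K\"ahler--Einstein problem}, Surv. Differ. Geom. 17 (2012).

\bibitem[FR]{FR} J. Fine and J. Ross, \emph{A note on positivity of the CM line bundle}, Int. Math. Res. Not. (2006).

\bibitem[HX]{HX} C. Hacon and C. Xu, \emph{Existence of log canonical closures}, Invent. Math. 192 (2013).

\bibitem[Hat]{Hat} M. Hattori, \emph{Minimizing CM degree and specially K-stable varieties}, Int. Math. Res. Not. (2024).

\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Families of varieties of general type}, Cambridge University Press, 2023.

\bibitem[LWX]{LWX} C. Li, X. Wang and C. Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc. 34 (2021).

\bibitem[LX]{LX} C. Li and C. Xu, \emph{Special test configuration and K-stability of Fano varieties}, Ann. of Math. 180 (2014).

\bibitem[Nak]{Nak} N. Nakayama, \emph{Invariance of the plurigenera of algebraic varieties under minimal model conjectures}, Topology 25 (1986).

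\bibitem[Oda1]{Oda1} Y. Odaka, \emph{A generalization of the Ross--Thomas slope theory}, Osaka J. Math. 50 (2013).

\bibitem[Oda2]{Oda2} Y. Odaka, \emph{The GIT stability of polarized varieties via discrepancy}, Ann. of Math. 177 (2013).

\bibitem[Oda3]{Oda3} Y. Odaka, \emph{On the moduli of K\"ahler--Einstein Fano manifolds}, arXiv:1211.4833.

\bibitem[OS]{OS} Y. Odaka and S. Sun, \emph{Testing log K-stability by blowing up formalism}, Ann. Fac. Sci. Toulouse Math. 24 (2015).

\bibitem[SD]{SD} Z. Sj\"ostr\"om Dyrefelt, \emph{Optimal lower bounds for Donaldson's J-functional}, Adv. Math. 374 (2020).

\bibitem[Tru]{Tru} A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, with an appendix by S. Boucksom, arXiv:2605.30063.

\bibitem[WX]{WX} X. Wang and C. Xu, \emph{Nonexistence of asymptotic GIT compactification}, Duke Math. J. 163 (2014).

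\bibitem[Xu]{Xu} C. Xu, \emph{K-stability of Fano varieties: an algebro-geometric approach}, EMS Surv. Math. Sci. 8 (2021).

\end{thebibliography}

\end{document}
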